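\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{example*}{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
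\DeclareMathOperator{\gr}{gr}

\title[Monodromy and multiplicity]{On the Monodromy and the Multiplicity of Hypersurface Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the embedded topological type of a complex hypersurface germ bounds its multiplicity, with no hypothesis on the singular locus. This settles the boundedness form of Zariski's multiplicity question. The bound comes from a sharp gradient inequality, whose exponent is determined by the minimal polynomial of the monodromy on the sheaf of nearby cycles. The same inequality shows that the multiplicity is at most the degree of the Bernstein--Sato polynomial, and that the L\^e numbers and the \L ojasiewicz exponent take finitely many values on each topological type. The proof rests on the coherence of the Hodge filtration on nearby cycles.
\end{abstract}

\subjclass[2020]{32S25, 32S40, 14B05, 14F10}
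\keywords{Zariski's multiplicity question, nearby cycles, Bernstein--Sato polynomial, \L ojasiewicz inequality, L\^e numbers}

\maketitle
\tableofcontents

All functions in this paper are nonzero holomorphic germs $(\CC^n,0)\to(\CC,0)$, unless we say otherwise. We write $\cO=\CC\{x_1,\dots,x_n\}$. For such a germ $f$, we denote by $V(f)$ its zero set, by $\mult f$ its order at the origin, and by $J_f=(\partial_1f,\dots,\partial_nf)\subset\cO$ its Jacobian ideal.

\section{Introduction}

Two reduced germs $f$ and $g$ have the same \textit{embedded topological type} if there is a germ of homeomorphism
\[(\CC^n,V(f),0)\to(\CC^n,V(g),0).\]
Zariski \cite{Zar} asked whether this forces $\mult f=\mult g$; see \cite{Eyr} for a survey. The boundedness form of his question asks whether the multiplicity takes only finitely many values on each topological type. For isolated singularities this is classical, because the Milnor number is a topological invariant and satisfies $\mu(f)\ge(\mult f-1)^n$. For non-isolated singularities no such inequality holds for the Betti numbers of the Milnor fiber, and to our knowledge the problem has remained open.

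We solve it in general. The monodromy acts on the perverse sheaf of nearby cycles of $f$. We call the degree of its minimal polynomial near the origin the \textit{monodromy degree} of $f$, and denote it by $d(f)$; see Definition \ref{def:d}.

\begin{introthm}\label{thm:A}
Let $f$ be a reduced germ with irreducible factors $f_1,\dots,f_r$. Every reduced germ $g$ with the embedded topological type of $f$ satisfies
\[\mult g\le d(f_1)+\dots+d(f_r).\]
\end{introthm}

This is an upper bound, and we make no claim about the equality of multiplicities asked for by Zariski. The bound is attained in cases where the monodromy of the Milnor fibers carries no information.

\begin{example*}
Let $f$ be the determinant of a generic $k\times k$ matrix. At a matrix of corank $j$, the Milnor fiber has the homotopy type of $\mathrm{SL}_j(\CC)$, and the monodromy acts as the identity on its cohomology. Nevertheless $d(f)=k$; see Example \ref{ex:sharp}. Hence a hypersurface with the topological type of $V(f)$ has multiplicity at most $k=\mult f$.
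\end{example*}

The monodromy degree can be estimated by more familiar invariants. Let $b_f(s)$ be the local Bernstein--Sato polynomial of $f$. Let $e(f)$ be the number of complex numbers that occur as eigenvalues of the Milnor monodromy at points of $V(f)$ in every neighborhood of the origin.

\begin{introthm}\label{thm:B}
For every germ $f$, reduced or not,
\[\mult f\le d(f)\le\min\{\deg b_f,\ n\cdot e(f)\}.\]
Moreover, $\deg b_f=2$ if and only if $f=x_1^2+\dots+x_k^2$ in suitable coordinates, for some $k\ge1$.
\end{introthm}

The closest earlier results are the following. A'Campo \cite{AC73} and L\^e \cite{Le} showed that the monodromy detects smoothness, and Brian\c con and Maisonobe \cite{BM} showed that $b_f=s+1$ only for smooth germs. These correspond to the cases $d(f)=1$ and $\deg b_f=1$. A'Campo \cite{AC75} also proved that the Lefschetz number of the $k$-th power of the monodromy vanishes for $0<k<\mult f$. This bounds the multiplicity when the monodromy zeta function is nontrivial, a condition that fails in the example above. For isolated singularities, McLean \cite{McL} recovered the multiplicity from the embedded contact link, and Fern\'andez de Bobadilla and Pe\l ka \cite{FP} proved that $\mu$-constant families are equimultiple.

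\medskip

Both theorems come from the following relation between the monodromy and the Jacobian ideal. A bar denotes integral closure.

\begin{introthm}\label{thm:C}
Let $f$ be any germ, and put $d=d(f)$. Then $f^{d-1}\in\overline{J_f^{\,d}}$. Equivalently, there is a constant $C$ such that
\[|f|^{1-1/d}\le C\,|\nabla f|\]
near the origin.
\end{introthm}

The proof is Hodge-theoretic. On the graded pieces of the Hodge filtration, the logarithm of the monodromy acts as multiplication by $f$, while vector fields act through $J_f$. The first of these observations goes back to Scherk \cite{Sch} and Varchenko \cite{Var}, who used it for isolated singularities to compare the monodromy with multiplication by $f$ on the Milnor algebra. We apply it in large degree, where Saito's theory \cite{Sai88} shows that the filtration is generated by vector fields. The comparison then becomes an equation of integral dependence.

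\medskip

Theorem \ref{thm:C} controls more than the multiplicity. Let $\lambda^0,\dots,\lambda^{n-1}$ be the generic L\^e numbers of $f$, which are Massey's substitute for the Milnor number \cite{Mas}. They are not topological invariants \cite{FG}. Let $\theta(f)$ be the \textit{\L ojasiewicz exponent}, that is, the least $\theta$ for which an inequality $|f|^\theta\le C|\nabla f|$ holds near the origin.

\begin{introthm}\label{thm:D}
Let $f$ be a reduced singular germ, and put $d=d(f)$. Then
\[\sum_{j=0}^{n-1}(d-1)^j\lambda^j\le(d-1)^n.\]
The generic L\^e numbers and the \L ojasiewicz exponent take only finitely many values on each embedded topological type.
\end{introthm}

For a homogeneous polynomial, with its degree in place of $d$, the two sides are equal by Massey's Pl\"ucker formula \cite[Chapter 4]{Mas}. Thus $d(f)$ plays the role of a degree for an arbitrary germ.

\section{Preliminaries}

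\subsection{Nearby cycles and the monodromy degree}\label{sec:nearby}
Represent $f$ on a small ball $X$, and let $i\colon Z\to X$ be the inclusion of $Z=V(f)$. Consider the infinite cyclic cover
\begin{equation}\label{eq:cover}
\widetilde U=\{(x,w)\in(X\setminus Z)\times\CC: f(x)=e^{2\pi iw}\}
\end{equation}
of $X\setminus Z$, with its projection $\pi\colon\widetilde U\to X$. The perverse sheaf of \textit{nearby cycles} is
\[\Psi_f=i^{-1}R\pi_*\CC_{\widetilde U}[n-1].\]
The deck transformation $w\mapsto w+1$ induces the \textit{monodromy} $T$ of $\Psi_f$. Up to shift, the stalk at $x\in Z$ is the cohomology of the Milnor fiber at $x$, with its monodromy.

\begin{definition}\label{def:d}
The \textit{monodromy degree} $d(f)$ is the least degree of a nonzero polynomial $p$ such that $p(T)=0$, as an endomorphism of $\Psi_f$, on some neighborhood of the origin.
\end{definition}

Near the origin, $\Psi_f$ is a finite direct sum of generalized eigensheaves $\Psi_{f,\lambda}$. Let $\nu_\lambda$ be the least integer $\nu\ge0$ such that $(T-\lambda)^\nu$ vanishes on $\Psi_{f,\lambda}$ near the origin. Then
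\begin{equation}\label{eq:d}
d(f)=\sum_\lambda\nu_\lambda,\qquad e(f)=\#\{\lambda:\nu_\lambda>0\}.
\end{equation}
A morphism of perverse sheaves can be nonzero and still induce zero on all cohomology stalks. For this reason, $\nu_\lambda$ may exceed the size of every Jordan block of every Milnor monodromy.

\subsection{The $V$-filtration and the Hodge filtration}
Let $\cD=\cO\langle\partial_1,\dots,\partial_n\rangle$. The stalk at the origin of the direct image of $\cO_X$ under the graph embedding of $f$ is
\[B=\bigoplus_{k\ge0}\cO\,\partial_t^k\delta,\]
with actions given, for $h\in\cO$, by
\begin{align*}
t\cdot h\partial_t^k\delta&=fh\,\partial_t^k\delta-kh\,\partial_t^{k-1}\delta,\\
\partial_i\cdot h\partial_t^k\delta&=(\partial_ih)\,\partial_t^k\delta-(\partial_if)h\,\partial_t^{k+1}\delta.
\end{align*}
Put $s=-\partial_tt$, so that $ts=(s+1)t$. The submodule $M=\cD[s]\delta$ is stable under $t$, and $b_f$ is the minimal polynomial of $s$ on $M/tM$.

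\begin{theorem}[Kashiwara \cite{Kas}, Malgrange \cite{Mal}]\label{thm:KM}
There is a decreasing, exhaustive, discrete and left continuous filtration $(V^\alpha)_{\alpha\in\QQ}$ of $B$ by $\cD[s]$-submodules, with the following properties.
\begin{enumerate}
\item $tV^\alpha\subset V^{\alpha+1}$, with equality when $\alpha>0$.
\item The operator $s+\alpha$ is nilpotent on $\gr_V^\alpha=V^\alpha/V^{>\alpha}$.
\item For $0<\alpha\le1$, the module $\gr_V^\alpha$ is the stalk of the regular holonomic $\cD_X$-module that corresponds to $\Psi_{f,\lambda}$, where $\lambda=e^{-2\pi i\alpha}$. Under this correspondence, $T=e^{2\pi is}$.
\end{enumerate}
\end{theorem}

The opposite convention for $T$ would change nothing below. On $\gr_V^\alpha$, the operator $e^{2\pi is}-\lambda$ is the product of $s+\alpha$ and a commuting automorphism. Since the Riemann--Hilbert correspondence is faithful, we get
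\begin{equation}\label{eq:nu}
\nu_\lambda=\min\{\nu\ge0:(s+\alpha)^\nu\gr_V^\alpha=0\}\qquad(0<\alpha\le1,\ \lambda=e^{-2\pi i\alpha}).
\end{equation}

Up to a shift of indices, the \textit{Hodge filtration} on $B$ is $F_kB=\bigoplus_{j\le k}\cO\,\partial_t^j\delta$. Submodules and subquotients of $B$ carry the induced filtrations. The next statement is part of the theorem that $\cO_X$ underlies a Hodge module. It is the only input from Hodge theory that we need.

\begin{theorem}[Saito {\cite[3.2.1 and Th\'eor\`eme 5.4.3]{Sai88}}]\label{thm:Saito}
For $0<\alpha\le1$, the filtration $F$ on $\gr_V^\alpha$ is good. That is, $\gr^F\gr_V^\alpha$ is finitely generated over $\gr^F\cD=\cO[\xi_1,\dots,\xi_n]$.
\end{theorem}

\subsection{Background on integral closure}
We use the following standard criteria; see \cite{LT} and \cite[Chapter 1]{HS}.

\begin{lemma}\label{lem:integral}
Let $I=(g_1,\dots,g_l)\subset\cO$ be a nonzero ideal, and let $h\in\cO$. The following are equivalent:
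\begin{enumerate}
\item $h\in\overline I$;
\item $hN\subset IN$ for some nonzero ideal $N\subset\cO$;
\item $|h|\le C\max_j|g_j|$ near the origin, for some constant $C$;
\item $\ord(h\circ\varphi)\ge\min_j\ord(g_j\circ\varphi)$ for every holomorphic arc $\varphi\colon(\CC,0)\to(\CC^n,0)$;
\item $h\in I\cO_Y$ near the fiber over the origin, for some (equivalently, any) normal proper modification $Y$ on which $I\cO_Y$ is invertible.
\end{enumerate}
\end{lemma}

Section \ref{sec:Le} also uses Teissier's idealistic Bertini theorem \cite{Tei73}. It is often stated for isolated singularities, so we recall the argument.

\begin{lemma}[Teissier]\label{lem:Bertini}
Let $n\ge2$. For almost every hyperplane $H$ through the origin, the ideals $J_f\cO_H$ and $J_{f|_H}$ have the same integral closure.
\end{lemma}

\begin{proof}
Write $x=(x_1,\dots,x_{n-1})$ and $G(x,a)=f(x,a\cdot x)$, where $a$ ranges over a ball $A\subset\CC^{n-1}$. Near $\{0\}\times A$, consider the ideals $\mathfrak n=(x_1,\dots,x_{n-1})$ and $K=(G_{x_1},\dots,G_{x_{n-1}})$. Let $\rho$ be the normalized blow-up of $\mathfrak nK$. For almost every $a$, each component $E$ of the divisor of $\mathfrak nK$ that meets $\rho^{-1}(0,a)$ satisfies $\rho(E)\supset\{0\}\times A$. Fix such an $E$, and let $v$ be the order of vanishing along it.

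We first check that $v(G)>0$. This is clear if $v(\mathfrak n)>0$. Otherwise $K$ vanishes on the irreducible set $S=\rho(E)$, so $G$ is locally constant on the fibers of $S\to A$. It therefore vanishes on the germ at $(0,a)$ of every fiber. These germs have dimension at least $\dim S-\dim A$. Hence $S\cap V(G)$ has the dimension of $S$, and $G$ vanishes on $S$.

As $E$ dominates $A$, at a general point of $E$ there are coordinates $(u,a,w)$ with $E=\{u=0\}$. The vector fields $u\partial_u$ and $\partial_{a_j}$ do not decrease $v$. By the chain rule,
\[u\partial_u(G\circ\rho)=\sum_iG_{x_i}\,u\partial_u(x_i\circ\rho),\qquad G_{a_j}=\partial_{a_j}(G\circ\rho)-\sum_iG_{x_i}\,\partial_{a_j}(x_i\circ\rho).\]
The first identity gives $v(G)\ge v(\mathfrak nK)$, and the second then gives $v(G_{a_j})\ge v(\mathfrak nK)$ for every $j$. Since $G_{a_j}=x_j\,\partial_nf$, we obtain $v(\partial_nf)\ge v(K)$.

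By Lemma \ref{lem:integral}, the function $(\partial_nf)(x,a\cdot x)$ is integral over $K$ at $(0,a)$ for almost every $a$. The same holds for $\partial_if=G_{x_i}-a_i\partial_nf$. Now fix $a$ and restrict to $H=\{x_n=a\cdot x\}$.
\end{proof}

\section{Leading coefficients of the \texorpdfstring{$V$}{V}-filtration}

In this section we translate Theorem \ref{thm:Saito} into a statement about ideals of $\cO$.

Identify $\gr^FB$ with the polynomial ring $\cO[\tau]$. The \textit{symbol} of $u=\sum_{j\le k}h_j\partial_t^j\delta$, where $h_k\ne0$, is $\sigma(u)=h_k\tau^k$. Since $\cO$ is a domain, every nonzero $u\in B$ satisfies
\begin{equation}\label{eq:symbols}
\sigma(tu)=f\,\sigma(u),\qquad\sigma(su)=-f\tau\,\sigma(u).
\end{equation}
In particular, $t$ is injective on $B$. The class $\xi_i$ of $\partial_i$ acts on $\cO[\tau]$ as multiplication by $-(\partial_if)\tau$.

Define ideals $I_k\subset\cO$ by
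\[\gr^FV^{>0}=\bigoplus_{k\ge0}I_k\tau^k.\]
Ideals of this kind appear in Saito's microlocal $V$-filtration \cite{Sai94} and in the higher multiplier ideals of Schnell and Yang \cite{SY}.

\begin{proposition}\label{prop:stable}
The ideals $I_k$ are nonzero, and $I_{k+1}=J_fI_k$ for all sufficiently large $k$. In particular, $V^{>0}$ is a finitely generated $\cD$-module.
\end{proposition}

\begin{proof}
Since $V^{>0}$ is a $\cD$-module, we have $J_fI_k\subset I_{k+1}$ for all $k$. For large $c$, the element $t^c\delta=f^c\delta$ lies in $V^{>0}$. Hence $I_0\neq0$, and so $I_k\ne0$ for all $k$.

By Theorem \ref{thm:KM}(1) we have $V^{>1}=tV^{>0}$. Together with \eqref{eq:symbols}, this gives $\gr^FV^{>1}=f\cdot\gr^FV^{>0}$. The module
\[\bigoplus_{k\ge0}(I_k/fI_k)\,\tau^k=\gr^FV^{>0}/\gr^FV^{>1}\]
has a finite filtration whose quotients are the modules $\gr^F\gr_V^\alpha$ with $0<\alpha\le1$. By Theorem \ref{thm:Saito}, it is finitely generated over $\cO[\xi_1,\dots,\xi_n]$. Thus
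\[I_{k+1}=J_fI_k+fI_{k+1}\]
for large $k$. As $f$ lies in the maximal ideal of $\cO$, Nakayama's lemma gives $I_{k+1}=J_fI_k$. It follows that $\gr^FV^{>0}$ is finitely generated over $\gr^F\cD$, which implies the last assertion.
\end{proof}

\section{Monodromy and the Jacobian ideal}

We first prove the gradient inequality. We then compare $d(f)$ with the Bernstein--Sato polynomial and discuss some cases of equality.

\begin{theorem}[$\implies$ Theorem \ref{thm:C}]\label{thm:main}
Let $d=d(f)$. Then $f^{d-1}\in\overline{J_f^{\,d}}$, and $\mult f\le d$.
\end{theorem}

\begin{proof}
Consider the polynomial
\[p(s)=\prod_{0<\alpha\le1}(s+\alpha)^{\nu_{\exp(-2\pi i\alpha)}}.\]
It is monic of degree $d$ by \eqref{eq:d}. By \eqref{eq:nu}, the factor indexed by $\alpha$ maps $V^\alpha$ into $V^{>\alpha}$. Applying the factors in increasing order of $\alpha$, we get
\[p(s)V^{>0}\subset V^{>1}=tV^{>0}.\]

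Let $h\in I_k$ be nonzero, and choose $u\in V^{>0}$ with $\sigma(u)=h\tau^k$. Write $p(s)u=tw$ with $w\in V^{>0}$. Taking symbols and using \eqref{eq:symbols}, we find
\[(-f)^dh\,\tau^{k+d}=f\,\sigma(w).\]
Therefore $f^{d-1}I_k\subset I_{k+d}$. For large $k$, Proposition \ref{prop:stable} turns this into
\[f^{d-1}I_k\subset J_f^{\,d}\,I_k.\]
Since $I_k\ne0$, Lemma \ref{lem:integral} gives both the integral dependence and the inequality in Theorem \ref{thm:C}.

Let $m=\mult f$. Along a general line through the origin, $f$ has order $m$, and every element of $J_f$ has order at least $m-1$. Hence $(d-1)m\ge d(m-1)$, which says that $m\le d$.
\end{proof}

The next estimates follow from the usual comparison of the filtrations $V^\bullet$ and $t^\bullet M$.

\begin{proposition}\label{prop:upper}
For every $\lambda$, the following hold.
\begin{enumerate}
\item The integer $\nu_\lambda$ is at most the number of roots $\beta$ of $b_f$ with $e^{2\pi i\beta}=\lambda$, counted with multiplicity.
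\item $\nu_\lambda\le n$.
\end{enumerate}
Consequently $d(f)\le\deg b_f$ and $d(f)\le n\cdot e(f)$.
\end{proposition}

\begin{proof}
(1) We may assume that $\lambda=e^{-2\pi i\alpha}$ with $\alpha\in\QQ\cap(0,1]$. The operator $t^k\partial_t^k$ is a polynomial in $s$, so every element of $B$ is carried into $M$ by some power of $t$. Since $V^{>0}$ is finitely generated over $\cD$, there is an integer $c\ge0$ with $V^{>c}=t^cV^{>0}\subset M$.

Put $Q=\gr_V^{\alpha+c}$. The map $t^c\colon\gr_V^\alpha\to Q$ is bijective, and it intertwines $s+\alpha$ with $s+\alpha+c$. Let $Q_j$ be the image of $V^{\alpha+c}\cap t^jM$ in $Q$. Then $Q_0=Q$. Also $Q_j=0$ for large $j$, because $M$ lies in some step of the $V$-filtration. We have
\[b_f(s+j)\,t^jM=t^j\,b_f(s)M\subset t^{j+1}M,\]
so $b_f(s+j)$ kills $Q_j/Q_{j+1}$. As $s+\alpha+c$ is nilpotent on $Q$, this quotient is killed by $(s+\alpha+c)^{m_j}$, where $m_j$ is the multiplicity of $j-\alpha-c$ as a root of $b_f$. By \eqref{eq:nu}, we conclude that $\nu_\lambda\le\sum_jm_j$.

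(2) Let $\rho\colon Y\to X$ be a log resolution of $f$ that is an isomorphism over $X\setminus Z$. By proper base change, $\Psi_{f,\lambda}=R\rho_*\Psi_{f\circ\rho,\lambda}$, compatibly with $T$. Locally on $Y$, the function $f\circ\rho$ is a monomial $y_1^{a_1}\cdots y_n^{a_n}$. Its Bernstein--Sato polynomial divides $\prod_i\prod_{j=1}^{a_i}(s+j/a_i)$, which has at most $n$ roots in each class modulo $\ZZ$. By (1), the operator $(T-\lambda)^n$ vanishes locally on $\Psi_{f\circ\rho,\lambda}$. It then vanishes globally, since morphisms of perverse sheaves form a sheaf. Now apply $R\rho_*$.

The last assertion follows from \eqref{eq:d}.
\end{proof}

This proves the inequalities in Theorem \ref{thm:B}. They cannot be improved.

\begin{example}\label{ex:sharp}
(1) For $f=(x_1\cdots x_n)^a$, the numbers $\mult f$, $\deg b_f$ and $n\cdot e(f)$ are all equal to $na$.

(2) Let $f$ be a relative invariant of degree $k$ of a reductive prehomogeneous vector space, such as the generic $k\times k$ determinant. There is a functional equation $f^*(\partial)f^{s+1}=b(s)f^s$ with $\deg b=k$; see \cite[Chapter 2]{Kim}. Hence $\mult f=d(f)=\deg b_f=k$.

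Whenever $\mult f=d(f)$, restriction to a general line shows that the exponent $1-1/d$ in Theorem \ref{thm:C} is optimal.
\end{example}

The last assertion of Theorem \ref{thm:B} is contained in the next result. Its final step, that the exponent $1/2$ characterizes Morse--Bott functions, is known; see Feehan \cite{Fee}.

\begin{corollary}\label{cor:two}
The following are equivalent:
\begin{enumerate}
\item $f=x_1^2+\dots+x_k^2$ in suitable coordinates, for some $k\ge1$;
\item $\deg b_f=2$;
\item $d(f)=2$.
\end{enumerate}
\end{corollary}

\begin{proof}
A germ of multiplicity one has $d(f)=\deg b_f=1$, so each condition implies $\mult f\ge2$. In case (1) we have $b_f=(s+1)(s+k/2)$, which gives (2). The inequalities $2\le\mult f\le d(f)\le\deg b_f$ show that (2) implies (3).

Assume (3). By the splitting lemma, we can write
\[f=x_1^2+\dots+x_k^2+g(x_{k+1},\dots,x_n),\]
where $g$ is zero or has order $m\ge3$. Restricting the relation $f\in\overline{J_f^{\,2}}$ to $x_1=\dots=x_k=0$ gives $g\in\overline{J_g^{\,2}}$. If $g\ne0$, this yields $m\ge2(m-1)$, which is false. So $g=0$.
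\end{proof}

For an isolated singularity, the classical estimate $|\nabla f|\ge c|x|^{\mu}$ involves the degree $\mu$ of the characteristic polynomial of the monodromy. The minimal polynomial is enough.

\begin{corollary}
Suppose that $f$ has an isolated singularity. Let $D$ be the degree of the minimal polynomial of the monodromy on the reduced cohomology of the Milnor fiber. Then $|\nabla f(x)|\ge c|x|^D$ near the origin, for some $c>0$.
\end{corollary}

\begin{proof}
The sheaf $\Phi_f$ of vanishing cycles is supported at the origin, where its stalk is this reduced cohomology. For $\lambda\ne1$, we have $\Psi_{f,\lambda}=\Phi_{f,\lambda}$. Let $N$ be the logarithm of the monodromy on the unipotent parts. On $\Psi_{f,1}\neq 0$, we have $N^{k+1}=\mathrm{Var}\circ N^k\circ\mathrm{can}$. Here $\mathrm{can}\colon\Psi_{f,1}\to\Phi_{f,1}$ is surjective and $\mathrm{Var}$ is injective, because $\CC_X[n]$ has no nonzero subobject or quotient supported on $Z$. It follows that $d(f)=D+1$.

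Let $L$ be the least exponent with $|\nabla f|\ge c|x|^L$. Teissier \cite[\S1.7]{Tei77} proved that $\theta(f)=L/(L+1)$. Theorem \ref{thm:C} gives $\theta(f)\le D/(D+1)$, so $L\le D$.
\end{proof}

\begin{remark}
Let $\mathfrak a=(f_1,\dots,f_l)$ be a nonzero proper ideal on a smooth complex variety, and put $g=\sum_iy_if_i$. Musta\c t\u a \cite[Theorem 1.1]{Mus} proved that $b_g=(s+1)b_{\mathfrak a}$. The order of $g$ at $(x,0)$ is $1+\ord_x\mathfrak a$. Theorem \ref{thm:B} therefore gives $\ord_x\mathfrak a\le\deg b_{\mathfrak a}$ at every point $x$.
\end{remark}

\section{Application to Zariski's question}

The pair $(\Psi_f,T)$ is built from an infinite cyclic cover of the complement of $V(f)$. A homeomorphism need not preserve this cover, since it may reverse some meridians and preserve others. This is the only ambiguity.

\begin{proposition}\label{prop:top}
Let $f$ be a reduced germ with $r$ irreducible factors. On reduced germs with the embedded topological type of $f$, the monodromy degree takes at most $2^r$ values. If $r=1$, it is constant.
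\end{proposition}

\begin{proof}
Write $f=f_1\cdots f_r$. For $\varepsilon\in\{\pm1\}^r$, the function $f^\varepsilon=\prod_jf_j^{\varepsilon_j}$ is invertible on $X\setminus Z$. Using it in place of $f$ in \eqref{eq:cover}, we obtain a complex $\Psi_\varepsilon$ on $Z$ with an automorphism $T_\varepsilon$.

Let $h\colon(\CC^n,V(f),0)\to(\CC^n,V(g),0)$ be a germ of homeomorphism, with $g$ reduced. We claim that $h^{-1}(\Psi_g,T)\simeq(\Psi_\varepsilon,T_\varepsilon)$ near the origin, for some $\varepsilon$.

Shrink $X$ to a Milnor ball for $f$ on which $h$ and $g\circ h$ are defined. The group $H_1(X\setminus Z,\ZZ)$ is free on the meridians of the components $V(f_j)$. The singular locus of $V(g)$ is closed and nowhere dense in $V(g)$. Hence each $V(f_j)$ contains a smooth point $x$ of $Z$ such that $h(x)$ is a smooth point of $V(g)$. The local first homology groups of the complements at $x$ and $h(x)$ are infinite cyclic, and $h$ identifies them. Since $g$ is reduced, it is a local coordinate at $h(x)$. So $g\circ h$ has winding number $\varepsilon_j=\pm1$ along the meridian of $V(f_j)$.

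Thus $g\circ h$ and $f^\varepsilon$ induce the same map $H_1(X\setminus Z,\ZZ)\to H_1(\CC^*,\ZZ)$. We can therefore write $g\circ h=f^\varepsilon e^{2\pi i\phi}$, with $\phi$ continuous on $X\setminus Z$. The map
\[(x,w)\mapsto(h(x),\,w+\phi(x))\]
is a homeomorphism between the two cyclic covers. It lies over $h$ and commutes with the deck transformations. This proves the claim.

It follows that $d(g)$ depends only on $\varepsilon$. Replacing $\varepsilon$ by $-\varepsilon$ keeps the complex and inverts its automorphism, so it does not change the degree of the minimal polynomial. For $r=1$, this gives $d(g)=d(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
A homeomorphism between germs of complex analytic sets maps irreducible components onto irreducible components \cite[Lemma A.8]{GL}. We can therefore write $g=g_1\cdots g_r$, where $g_j$ is irreducible and has the embedded topological type of $f_j$. By Theorem \ref{thm:main} and Proposition \ref{prop:top},
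\[\mult g=\sum_j\mult g_j\le\sum_jd(g_j)=\sum_jd(f_j).\qedhere\]
\end{proof}

When $d(f)=2$, the topological type determines the analytic type, whatever the dimension of the singular locus.

\begin{corollary}
Let $3\le k\le n$. A reduced germ $g$ with the embedded topological type of $x_1^2+\dots+x_k^2$ is equal to $x_1^2+\dots+x_k^2$ in suitable coordinates.
\end{corollary}

\begin{proof}
The quadric is irreducible, so $d(g)=2$ by Proposition \ref{prop:top}. By Corollary \ref{cor:two}, the germ $g$ is a sum of $l$ squares of coordinates, for some $l$. The proof of Proposition \ref{prop:top} identifies the stalks of the nearby cycles at the origin. These are the cohomology groups of $S^{k-1}$ and $S^{l-1}$, so $l=k$.
\end{proof}

\section{L\^e numbers and \L ojasiewicz exponents}\label{sec:Le}

In this section $f$ is reduced and singular, so that $d=d(f)\ge2$.

We recall the definitions from \cite[Chapter 1]{Mas}. Choose general linear coordinates $z_0,\dots,z_{n-1}$. Starting from $\Gamma^n=X$, one defines germs of effective $j$-cycles $\Gamma^j$ and $\Lambda^j$ by
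\[\Gamma^{j+1}\cdot V(\partial f/\partial z_j)=\Gamma^j+\Lambda^j,\]
where $\Lambda^j$ consists of the components that lie in the critical locus of $f$. Put $L_j=V(z_0,\dots,z_{j-1})$. The \textit{polar numbers} and the \textit{L\^e numbers} are the intersection numbers
\[\gamma^j=(\Gamma^j\cdot L_j)_0,\qquad\lambda^j=(\Lambda^j\cdot L_j)_0.\]
For general coordinates, all these intersections are proper and the numbers do not depend on the choice. We have $\gamma^n=1$ and $\gamma^0=0$.

\begin{proposition}\label{prop:Le}
For $0\le j\le n-1$, we have $\gamma^j+\lambda^j\le(d-1)\gamma^{j+1}$. Consequently,
\[\sum_{j=0}^{n-1}(d-1)^j\lambda^j\le(d-1)^n.\]
\end{proposition}

\begin{proof}
By Theorem \ref{thm:main} and repeated use of Lemma \ref{lem:Bertini}, we may choose the general coordinates so that
\begin{equation}\label{eq:slice}
(f|_{L_j})^{d-1}\in\overline{J_{f|_{L_j}}^{\,d}}\qquad\text{for }0\le j\le n-1.
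\end{equation}
The effective $1$-cycle $C=\Gamma^{j+1}\cdot L_j$ satisfies
\[(C\cdot V(\partial f/\partial z_j))_0=\gamma^j+\lambda^j,\qquad(C\cdot V(z_j))_0=\gamma^{j+1}.\]

Let $\varphi$ be the normalization of a branch of $C$. Let $p$ and $q$ be the orders of $\partial f/\partial z_j$ and $z_j$ along $\varphi$; both are finite. The coordinates $z_i$ with $i<j$ and the derivatives $\partial f/\partial z_i$ with $i>j$ vanish along $\varphi$. Hence $J_{f|_{L_j}}$ has order $p$ along $\varphi$, and
\[(f\circ\varphi)'=\Big(\frac{\partial f}{\partial z_j}\circ\varphi\Big)\,(z_j\circ\varphi)'.\]
So $f\circ\varphi$ has order $p+q$. Now \eqref{eq:slice} gives $(d-1)(p+q)\ge dp$, that is, $p\le(d-1)q$. Summing over the branches of $C$, with their multiplicities, proves the first assertion.

For the second, multiply the $j$-th inequality by $(d-1)^j$ and add. The terms involving $\gamma^1,\dots,\gamma^{n-1}$ cancel.
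\end{proof}

\begin{remark}
The reduced Betti number of the Milnor fiber in degree $n-1-j$ is at most $\lambda^j$ \cite[Theorem 3.3]{Mas}. Hence the reduced Betti number in degree $k$ is at most $(d-1)^{k+1}$.
\end{remark}

\begin{proposition}\label{prop:theta}
We have $\theta(f)=a/c$ for positive integers $a$ and $c$ with $a\le(d-1)^n$ and $c\le2a$.
\end{proposition}

\begin{proof}
Let $\rho\colon Y\to X$ be the normalized blow-up of $J_f$. Write $J_f\cO_Y=\cO_Y(-E)$, with $E=\sum_ia_iE_i$ near $\rho^{-1}(0)$. By Lemma \ref{lem:integral},
\[\theta(f)=\max_i\frac{a_i}{\ord_{E_i}f}.\]
Restriction to a general line shows that $\theta(f)\ge1-1/\mult f\ge1/2$. It therefore suffices to prove that $a_i\le(d-1)^n$ for all $i$.

We use the description of the L\^e cycles as Segre cycles of $J_f$, as in Gaffney and Gassler \cite{GG}. The divisor of $\partial f/\partial z_k$ on $Y$ is $E+H_k$. Here the $H_k$ are pullbacks of general hyperplanes under the finite map $Y\to X\times\mathbb P^{n-1}$. The intersection $H_{j+1}\cdots H_{n-1}$ has no component in $E$, and it pushes forward to $\Gamma^{j+1}$. By the projection formula,
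\[\Lambda^j=\sum_ia_i\,\rho_*(E_i\cdot H_{j+1}\cdots H_{n-1}),\]
and every summand is effective.

Fix $i$ and take $j=\dim\rho(E_i)$. The general fiber of $E_i\to\rho(E_i)$ has dimension $n-1-j$ and is finite over $\mathbb P^{n-1}$. So $\rho_*(E_i\cdot H_{j+1}\cdots H_{n-1})$ is a positive multiple of $\rho(E_i)$, which passes through the origin. Hence $a_i\le\lambda^j$, and $\lambda^j\le(d-1)^n$ by Proposition \ref{prop:Le}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
The inequality is Proposition \ref{prop:Le}. By Proposition \ref{prop:top}, the monodromy degree is bounded on each embedded topological type. For bounded $d$, Propositions \ref{prop:Le} and \ref{prop:theta} leave only finitely many possibilities for the L\^e numbers and for $\theta(f)$.
\end{proof}

\section{Further questions}

\noindent(1) By Theorem \ref{thm:A}, an irreducible germ with $\mult f=d(f)$ has the largest multiplicity in its topological type. Corollary \ref{cor:two} describes these germs when $d(f)=2$, and Example \ref{ex:sharp} gives others.

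\begin{question}
Which germs satisfy $\mult f=d(f)$? Which satisfy $\mult f=\deg b_f$?
\end{question}

\noindent(2) For reducible germs, Proposition \ref{prop:top} allows the monodromy degree to depend on the orientations of the meridians.

\begin{question}
Is $d(f)$ an invariant of the embedded topological type of every reduced germ?
\end{question}

\noindent(3) Proposition \ref{prop:Le} bounds the Betti numbers of the Milnor fiber in terms of $n$ and $d(f)$. It gives no bound on the order of the torsion in integral homology.

\begin{question}
Do the Milnor fibers of germs with given $n$ and $d(f)$ fall into finitely many homotopy types?
\end{question}

\begin{thebibliography}{Tei77}

\bibitem[AC73]{AC73} N. A'Campo, \textit{Le nombre de Lefschetz d'une monodromie}, Indag. Math. \textbf{35} (1973), 113--118.

\bibitem[AC75]{AC75} N. A'Campo, \textit{La fonction z\^eta d'une monodromie}, Comment. Math. Helv. \textbf{50} (1975), 233--248.

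\bibitem[BM96]{BM} J. Brian\c con and Ph. Maisonobe, \textit{Caract\'erisation g\'eom\'etrique de l'existence du polyn\^ome de Bernstein relatif}, in Algebraic Geometry and Singularities (La R\'abida, 1991), Progr. Math. \textbf{134}, Birkh\"auser, 1996, 215--236.

\bibitem[Eyr07]{Eyr} C. Eyral, \textit{Zariski's multiplicity question---a survey}, New Zealand J. Math. \textbf{36} (2007), 253--276.

\bibitem[Fee20]{Fee} P. M. N. Feehan, \textit{On the Morse--Bott property of analytic functions on Banach spaces with \L ojasiewicz exponent one half}, Calc. Var. Partial Differential Equations \textbf{59} (2020).

\bibitem[FG08]{FG} J. Fern\'andez de Bobadilla and T. Gaffney, \textit{The L\^e numbers of the square of a function and their applications}, J. Lond. Math. Soc. (2) \textbf{77} (2008), 545--557.

\bibitem[FP24]{FP} J. Fern\'andez de Bobadilla and T. Pe\l ka, \textit{Symplectic monodromy at radius zero and equimultiplicity of $\mu$-constant families}, Ann. of Math. (2) \textbf{200} (2024), 153--299.

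\bibitem[GG99]{GG} T. Gaffney and R. Gassler, \textit{Segre numbers and hypersurface singularities}, J. Algebraic Geom. \textbf{8} (1999), 695--736.

\bibitem[GL83]{GL} Y.-N. Gau and J. Lipman, \textit{Differential invariance of multiplicity on analytic varieties}, Invent. Math. \textbf{73} (1983), 165--188.

\bibitem[HS06]{HS} C. Huneke and I. Swanson, \textit{Integral Closure of Ideals, Rings, and Modules}, London Math. Soc. Lecture Note Ser. \textbf{336}, Cambridge Univ. Press, 2006.

\bibitem[Kas83]{Kas} M. Kashiwara, \textit{Vanishing cycle sheaves and holonomic systems of differential equations}, in Algebraic Geometry (Tokyo/Kyoto, 1982), Lecture Notes in Math. \textbf{1016}, Springer, 1983, 134--142.

\bibitem[Kim03]{Kim} T. Kimura, \textit{Introduction to Prehomogeneous Vector Spaces}, Transl. Math. Monogr. \textbf{215}, Amer. Math. Soc., 2003.

\bibitem[L\^e73]{Le} D. T. L\^e, \textit{Calcul du nombre de cycles \'evanouissants d'une hypersurface complexe}, Ann. Inst. Fourier \textbf{23} (1973), no. 4, 261--270.

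\bibitem[LT08]{LT} M. Lejeune-Jalabert and B. Teissier, \textit{Cl\^oture int\'egrale des id\'eaux et \'equisingularit\'e}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{17} (2008), 781--859.

\bibitem[Mal83]{Mal} B. Malgrange, \textit{Polyn\^omes de Bernstein--Sato et cohomologie \'evanescente}, Ast\'erisque \textbf{101--102} (1983), 243--267.

\bibitem[Mas95]{Mas} D. B. Massey, \textit{L\^e Cycles and Hypersurface Singularities}, Lecture Notes in Math. \textbf{1615}, Springer, 1995.

\bibitem[McL19]{McL} M. McLean, \textit{Floer cohomology, multiplicity and the log canonical threshold}, Geom. Topol. \textbf{23} (2019), 957--1056.

\bibitem[Mus19]{Mus} M. Musta\c t\u a, \textit{Bernstein--Sato polynomials for general ideals vs.\ principal ideals}, arXiv:1906.03086.

\bibitem[Sai88]{Sai88} M. Saito, \textit{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988), 849--995.

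\bibitem[Sai94]{Sai94} M. Saito, \textit{On microlocal $b$-function}, Bull. Soc. Math. France \textbf{122} (1994), 163--184.

\bibitem[Sch80]{Sch} J. Scherk, \textit{On the monodromy theorem for isolated hypersurface singularities}, Invent. Math. \textbf{58} (1980), 289--301.

\bibitem[SY23]{SY} C. Schnell and R. Yang, \textit{Higher multiplier ideals}, arXiv:2309.16763.

\bibitem[Tei73]{Tei73} B. Teissier, \textit{Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque \textbf{7--8} (1973), 285--362.

\bibitem[Tei77]{Tei77} B. Teissier, \textit{Vari\'et\'es polaires I. Invariants polaires des singularit\'es d'hypersurfaces}, Invent. Math. \textbf{40} (1977), 267--292.

\bibitem[Var81]{Var} A. N. Varchenko, \textit{On the monodromy operator in vanishing cohomology and the operator of multiplication by $f$ in the local ring}, Soviet Math. Dokl. \textbf{24} (1981), 248--252.

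\bibitem[Zar71]{Zar} O. Zariski, \textit{Some open questions in the theory of singularities}, Bull. Amer. Math. Soc. \textbf{77} (1971), 481--491.

\end{thebibliography}

\end{document}
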